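\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\ssm}{\smallsetminus}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cHom}{\mathcal{H}\mathit{om}}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
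\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[A Bia{\l}ynicki-Birula theorem for derived categories]{A Bia{\l}ynicki-Birula theorem for derived categories of complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complete intersection of nef divisors in a smooth projective toric variety, and let $S$ be a subtorus preserving these divisors. We prove that the nonequivariant derived categories of $X$ and of the fixed locus $X^S$ have semiorthogonal decompositions with the same components. In particular, if $X^S$ is finite, then $X$ has a full exceptional collection, and $\Db(X)$ has a bounded $t$-structure with finite-length heart. The torus may have rank one, and nothing is assumed about its orbits.

These statements follow from a localization theorem for toric Landau--Ginzburg models over an arbitrary smooth base.
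\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Let $X$ be a smooth complex projective variety with an action of $S = \Gm$. By the theorem of Bia{\l}ynicki-Birula~\cite{bb}, $X$ is a disjoint union of affine bundles over the connected components $Z_1, \ldots, Z_N$ of the fixed locus. The cohomology of $X$, and even its Chow motive~\cite{bro}, is therefore a direct sum of twists of those of the $Z_i$.

For coherent sheaves, there is a good counterpart in the equivariant setting. Achar and Treumann~\cite{at} introduced \emph{baric structures}, which filter a triangulated category by weight. They constructed such structures for group actions with finitely many orbits, and used them to obtain $t$-structures with finite-length hearts. Halpern-Leistner~\cite{hl} later attached a baric structure to each unstable stratum of geometric invariant theory. Applied to the Bia{\l}ynicki-Birula strata, his theorem decomposes the $S$-equivariant derived category of $X$ into infinitely many copies of the categories $\Db(Z_i)$. Twisting by a character of $S$ does not preserve this decomposition, so it does not descend to $\Db(X)$.

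One would like to know whether $\Db(X)$ is nevertheless assembled from the same pieces as $\Db(X^S)$. When $X^S$ is finite, this asks for a full exceptional collection, which would in turn give a finite-length heart with no equivariance and no finiteness of orbits. Such collections exist on toric varieties, by a theorem of Kawamata~\cite{kaw}, and on flag varieties, by a theorem of Samokhin and van der Kallen~\cite{svdk}. Both proofs rely on a large group acting with finitely many orbits.

The main goal of this paper is to answer the question for complete intersections of nef divisors in toric varieties, and for varieties whose Cox ring is a complete intersection with relations of nef degree. Only the action of $S$ is used, and the fixed locus may have any dimension. We show that $\Db(X)$ and $\Db(X^S)$ have semiorthogonal decompositions whose components agree up to order (Theorem~\ref{thm:ci}).

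The proof takes place in the larger class of toric Landau--Ginzburg models, where the wall-crossing theorem of Ballard, Favero and Katzarkov~\cite{bfk} provides a minimal model program. This program can end in categories that are not derived categories of varieties. A second goal of the paper is to show that $S$ is invisible on these minimal pieces: it fixes the critical locus, and the potential is nondegenerate in every direction that $S$ moves (Theorem~\ref{thm:minimal}). This is an analogue of the classical fact that $\Gm$ acts trivially on a smooth projective variety with nef canonical class. There remains the difficulty that a step which shrinks the category of a model may enlarge that of a fixed component. We deal with it by applying the Jordan--H\"older theorem of Kite and Segal~\cite{ks} to the fixed loci.

The paper is organized as follows. Section~\ref{sect:models} defines models and recalls wall-crossing, and Section~\ref{sect:examples} explains how varieties give rise to models. In Section~\ref{sect:mult}, we review the theorem of Kite and Segal in the form that we need. The next two sections concern torus actions: Section~\ref{sect:act1} treats critical loci and minimal phases, and Section~\ref{sect:act2} contains the main result, Theorem~\ref{thm:main}. The consequences for varieties are drawn in Section~\ref{sect:exc}.

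We end by stating the limits of the result. The question for an arbitrary smooth projective $S$-variety is not settled here, even when $X^S$ is finite. Our argument needs a presentation of $X$ by a toric model in order to keep decomposing the category after the first step.

\section{Toric Models}
\label{sect:models}

In this section we fix notation and recall the known results on which the paper depends. We work over $\C$, and we fix a smooth connected quasiprojective variety $B$, on which all groups act trivially. The reader may take $B$ to be a point.

\subsection{Models and phases}

\begin{defn}
A \emph{model} is a quadruple $M = (\Gamma, \chi, V, W)$, where $\Gamma$ is a torus, $\chi$ is a nontrivial character of $\Gamma$, $V$ is the total space of a $\Gamma$-equivariant vector bundle on $B$, and $W$ is a regular function on $V$ with $W(\gamma v) = \chi(\gamma)W(v)$.
\end{defn}

Let $T$ be the identity component of $\ker\chi$. Let $Q = (Q_1, \ldots, Q_n)$ be the weights of $T$ on a fiber of $V$, listed with multiplicity, and put $\kappa = \sum Q_i$. For $v \in V$, let $\cone(v) \subset X^*(T)_\R$ be the convex cone spanned by the weights in which $v$ has a nonzero component. For $\theta \in X^*(T)_\R$, the semistable locus is the open set
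\[
V(\theta) = \{ v \in V \mid \theta \in \cone(v) \}.
\]
We call $\theta$ \emph{generic} if it lies in no proper subspace spanned by weights. A \emph{chamber} is a connected component of the set of generic points, and $V(\theta)$ is constant on each chamber. A generic $\theta$ is \emph{minimal} if $-\kappa$ lies in the closure of its chamber. If the weights do not span $X^*(T)_\R$, then every generic $\theta$ is minimal and has $V(\theta) = \varnothing$.

For a $\Gamma$-stable open set $U \subset V$, let $\cD(U,W)$ be the idempotent completion of the absolute derived category of $\Gamma$-equivariant coherent factorizations of $W$; see~\cite{bfk-ker}. For generic $\theta$, we call $(M,\theta)$ a \emph{phase}, and we put
\[
\cD(M,\theta) = \cD(V(\theta), W).
\]
A point of $V$ is \emph{critical} if $dW$ vanishes there. We will use the standard fact that factorization categories are concentrated on the critical locus (see~\cite{orl-fc, ep}, and~\cite{bfk-ker} for the equivariant setting).

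\begin{prop}\label{prop:local}
Let $C \subset U$ be a $\Gamma$-stable closed subset containing all critical points of $U$. Then $\cD(U,W)$ is the idempotent completion of the absolute derived category of equivariant coherent factorizations whose terms are set-theoretically supported on $C$. In particular:
\begin{enumerate}
\item If $C$ is a finite disjoint union of closed sets $C_j$, and $U_j \subset U$ are $\Gamma$-stable open sets with $U_j \cap C = C_j$, then $\cD(U,W) \cong \bigoplus_j \cD(U_j,W)$.
\item As a thick subcategory, $\cD(U,W)$ is generated by direct images of factorizations on the reduced scheme $C$.
\end{enumerate}
\end{prop}

\subsection{Wall-crossing}

A subtorus $H \subset T$ determines a smaller model
\[
M^H = (\Gamma/H, \chi, V^H, W|_{V^H}),
\]
whose list of weights we denote by $Q^H$. We identify a primitive cocharacter with its image.

\begin{defn}
A \emph{crossing} consists of a primitive cocharacter $\lambda$ of $T$ and a point $\theta_0 \in \lambda^\perp$ that lies in no proper subspace spanned by weights, except possibly $\lambda^\perp$. Its \emph{index} is $k = \langle \kappa, \lambda\rangle$. We write $\theta_+$ and $\theta_-$ for points close to $\theta_0$ with $\langle \theta_+, \lambda \rangle > 0 > \langle \theta_-, \lambda\rangle$.
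\end{defn}

The points $\theta_\pm$ are generic for $M$, and $\theta_0$ is generic for $M^\lambda$. We do not insist that $\lambda^\perp$ be spanned by weights. Thus a crossing remains a crossing when $V$ is replaced by an equivariant subbundle.

Write $V = V_+ \oplus V^\lambda \oplus V_-$ according to the sign of the $\lambda$-weights. For $z \in V^\lambda$, the notation $z + V_\pm$ refers to an affine subspace of the fiber containing $z$. A cone spanned by weights contains $\theta_+$ exactly when it contains $\theta_0$ and one of its generators is positive on $\lambda$. Therefore
\begin{equation}\label{eqn:ss}
V(\theta_\pm) = V(\theta_0) \ssm \bigcup_{z \in V^\lambda(\theta_0)} (z + V_\mp).
\end{equation}
If $V^\lambda(\theta_0)$ is empty, nothing changes. Otherwise, this is an elementary wall-crossing in the sense of~\cite{bfk}, and the main theorem of that paper specializes as follows.

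\begin{thm}[{\cite[\S 3]{bfk}}]\label{thm:bfk}
At a crossing of index $k \ge 0$, the category $\cD(M,\theta_+)$ has a semiorthogonal decomposition consisting of one copy of $\cD(M,\theta_-)$ and $k$ copies of $\cD(M^\lambda, \theta_0)$.
\end{thm}

In the language of~\cite{at, hl}, the $k$ extra components are $k$ consecutive pure pieces of the baric structure defined by $\lambda$.

\begin{lem}\label{lem:path}
\begin{enumerate}
\item From any chamber one can reach a minimal chamber by finitely many crossings, each traversed from $\theta_+$ to $\theta_-$ and each of index $\ge 0$.
\item Any two minimal chambers are joined by crossings of index $0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1)~Follow the segment from a given generic $\theta$ to a general point $\theta'$ close to $-\kappa$. The point $\theta'$ is minimal, and the nongeneric points of the segment are crossings. At such a point, choose the sign of $\lambda$ so that $\langle\theta,\lambda\rangle > 0 > \langle\theta',\lambda\rangle$. Since $\theta'$ is close to $-\kappa$, we have $\langle \kappa,\lambda\rangle \ge 0$.

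(2)~Join general points of the two chambers that are close to $-\kappa$. Every hyperplane spanned by weights that meets this segment contains $\kappa$.
\end{proof}

It follows that, up to equivalence, $\cD(M,\theta)$ is the same category for all minimal $\theta$. We denote it by $\cA(M)$.

\section{Examples}
\label{sect:examples}

In this section, we describe the varieties to which our results apply.

\subsection{Complete intersections}

Let $T$ be a torus, let $V'$ and $E$ be $T$-equivariant vector bundles on $B$, and let $f: V' \to E$ be a $T$-equivariant morphism of schemes over $B$. These data define a model $M$ with
\[
\Gamma = T \times \Gm, \qquad V = V' \oplus E^\vee, \qquad W(x,p) = \langle p, f(x)\rangle,
\]
where $\Gm$ scales $E^\vee$ and $\chi$ is the second projection. Let $\theta$ be generic for $M$, and put $Y = f^{-1}(0) \cap V'(\theta)$.

\begin{defn}\label{defn:pres}
The data above form a \emph{nef presentation} of the variety $X = Y/T$ if the following conditions hold:
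\begin{enumerate}
\item The weights of $V'$ lie in an open half-space.
\item $T$ acts freely on $Y$, and $f$ is transverse to the zero section along $Y$.
\item If $f(x) = 0$ and $\theta + d \in \cone(x)$ for some nonnegative combination $d$ of weights of $E$, then $x \in Y$.
\end{enumerate}
The presentation is \emph{$S$-equivariant}, for a torus $S$, if $S$ acts linearly on $V'$ and $E$, commuting with $T$, and $f$ is $S$-equivariant.
\end{defn}

Such an $X$ is smooth, and it is projective over $B$. We allow it to be empty or disconnected.

\begin{prop}\label{prop:is}
For a nef presentation, the critical locus of $W$ in $V(\theta)$ is $Y \times \{0\}$, and $\cD(M,\theta) \cong \Db(X)$.
\end{prop}
\begin{proof}
Let $(x,p) \in V(\theta)$ be critical. Differentiating in $p$ gives $f(x) = 0$. Semistability of $(x,p)$ and condition~(3) then give $x \in Y$, and transversality gives $p = 0$. The converse is clear.

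Let $U \subset V'(\theta)$ be the open set on which $T$ acts freely. By Proposition~\ref{prop:local}, we may replace $V(\theta)$ by $U \times_B E^\vee$. Dividing by $T$, we obtain the $\Gm$-equivariant factorization category of $\langle p, f\rangle$ on a vector bundle over the smooth quasiprojective variety $U/T$. The theorem of Isik~\cite{isik} and Shipman~\cite{ship} identifies this with the bounded derived category of the zero scheme of the regular section $f$, which is $X$.
\end{proof}

\subsection{Nef divisors in a toric variety}
\label{sect:toric}

Let $B$ be a point. Let $P = V'(\theta)/T$ be the Cox presentation of a smooth projective toric variety, with $\theta$ a general ample class. Suppose $X \subset P$ is cut out transversally by sections $f_1, \ldots, f_c$ of nef line bundles. Conditions~(1) and~(2) are clear. Condition~(3) holds because $\theta + d$ is again ample, and all ample classes have the same semistable locus. If $S$ is a subtorus of the dense torus of $P$ preserving each divisor $\{f_j = 0\}$, then each $f_j$ is an eigenvector for a lift of $S$ to $V'$, so the presentation is $S$-equivariant.

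\subsection{Cox rings}
\label{sect:cox}

Again let $B$ be a point. Let $X$ be a connected smooth projective variety whose Picard group is free of finite rank. Assume that its Cox ring $R$ is finitely generated and is a complete intersection whose minimal relations have degrees that are nef on $X$. Take $T = \Hom(\Pic X, \Gm)$, and use a minimal homogeneous presentation to write $\Spec R = f^{-1}(0)$. The semistable locus in $\Spec R$ of any ample class is the universal torsor over $X$~\cite{hk}. So a general ample $\theta$ gives a nef presentation.

In this case, \emph{every} action of a torus $S$ on $X$ comes from an equivariant presentation. Indeed, linearizing a basis of $\Pic X$ makes $S$ act on $R$, and minimal generators and relations can be chosen to be $S$-eigenvectors.

\section{Background on Multiplicities}
\label{sect:mult}

Repeated use of Theorem~\ref{thm:bfk} and Lemma~\ref{lem:path} decomposes $\cD(M,\theta)$ into categories of the form $\cA(M^H)$. Kite and Segal~\cite{ks} proved that the multiplicities produced by this algorithm do not depend on the paths chosen. We need their theorem as a wall-crossing formula valid for an index of either sign, so we include a proof of that version.

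The notions of generic point, minimal point and crossing depend only on the pair $(T,Q)$. Call a subtorus $H \subset T$ \emph{flat} if $H^\perp \subset X^*(T)_\R$ is spanned by weights. There are finitely many flat subtori, and $T$ is one of them. If $H$ is flat, the preimage in $X^*(T)_\R$ of a subspace spanned by members of $Q|_H$ is spanned by weights. This has the following consequences for the pair $(H, Q|_H)$:
\begin{itemize}
\item If $\theta$ is generic, or minimal, then so is $\theta|_H$.
\item If $(\lambda,\theta_0)$ is a crossing and $\lambda \subset H$, then $(\lambda, \theta_0|_H)$ is a crossing.
\item If $(\lambda,\theta_0)$ is a crossing and $\lambda \not\subset H$, then $\theta_0|_H$ is generic.
\end{itemize}
Moreover, the flat subtori for $(T/\lambda, Q^\lambda)$ are the $H/\lambda$ with $H$ flat and $\lambda \subset H$.

\begin{lem}\label{lem:n}
There are integers $n(T,Q,\theta)$, defined for all pairs $(T,Q)$ and all generic $\theta$ and constant on chambers, with the following properties:
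\begin{enumerate}
\item $n(T,Q,\theta) = 1$ if $T$ is trivial.
\item $n(T,Q,\theta) = 0$ if $T$ is nontrivial and $\theta$ is minimal.
\item $n(T,Q,\theta_+) - n(T,Q,\theta_-) = k\, n(T/\lambda, Q^\lambda, \theta_0)$ at a crossing of index $k$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $r(T,Q,\theta) = \sum_I |\det (Q_i)_{i \in I}|$, where $I$ runs over the sets of indices for which $(Q_i)_{i \in I}$ is a basis of $X^*(T)_\R$ whose cone contains $\theta$. If $T$ is trivial, then $r = 1$.

At a crossing, such a cone contains exactly one of $\theta_\pm$ if and only if it has a facet in $\lambda^\perp$ containing $\theta_0$. If $Q_i$ is the remaining generator, the sign of $\langle Q_i,\lambda\rangle$ determines which of the two points it contains. The absolute value of its determinant is $|\langle Q_i,\lambda\rangle|$ times that of the facet. Summing over $i$, we find that
\begin{equation}\label{eqn:r}
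r(T,Q,\theta_+) - r(T,Q,\theta_-) = k\, r(T/\lambda, Q^\lambda, \theta_0).
\end{equation}
By Lemma~\ref{lem:path}, $r(T/H, Q^H, \cdot)$ takes the same value $\rho_H$ at all minimal points. Since $\rho_T = 1$, we may define $n$ by induction on $\dim T$ through the equation
\begin{equation}\label{eqn:n}
r(T,Q,\theta) = \sum_{H \text{ flat}} n(H, Q|_H, \theta|_H)\, \rho_H.
\end{equation}
Property~(1) and constancy on chambers are clear. We prove the other two properties by induction.

(2)~The terms of~\eqref{eqn:n} with $1 \ne H \ne T$ vanish. If the trivial subtorus is flat, its term equals the left-hand side. If it is not flat, the left-hand side is zero. In both cases, the term with $H = T$ vanishes.

(3)~By~\eqref{eqn:r}, and by~\eqref{eqn:n} for $T/\lambda$, the left-hand side of~\eqref{eqn:n} jumps by
\[
k \sum_{H \text{ flat},\ \lambda \subset H} n(H/\lambda, Q^\lambda|_H, \theta_0|_H)\,\rho_H.
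\]
On the right-hand side, a term with $\lambda \not\subset H$ does not jump. A term with $\lambda \subset H \ne T$ jumps by the corresponding term of this sum, by induction. Hence so does the term with $H = T$.
\end{proof}

Let $\fK$ be the free abelian group on the equivalence classes of nonzero $\C$-linear triangulated categories that occur below, and let $[0] = 0$. We impose no relations coming from semiorthogonal decompositions. Say that a category \emph{has type} $\alpha \in \fK$ if it admits a semiorthogonal decomposition $\langle \cA_1, \ldots, \cA_m\rangle$ with $\sum [\cA_j] = \alpha$. A category may have several types. For a phase $(M,\theta)$, put
\[
[M,\theta] = \sum_{H \text{ flat}} n(H, Q|_H, \theta|_H)\, [\cA(M^H)] \in \fK.
\]

\begin{prop}\label{prop:jh}
\begin{enumerate}
\item At a crossing of any index $k \in \Z$, we have
\[
[M,\theta_+] - [M,\theta_-] = k\,[M^\lambda,\theta_0].
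\]
\item If $\theta$ is minimal, then $[M,\theta] = [\cA(M)]$. In particular, $[M,\theta] = 0$ if the weights do not span.
\item The category $\cD(M,\theta)$ has type $[M,\theta]$.
\end{enumerate}
\end{prop}
\begin{proof}
The first two parts follow from Lemma~\ref{lem:n} and the observations preceding it. For the third, use induction on $\dim T$, and then on the number of crossings in Lemma~\ref{lem:path}(1). Part~(2) treats minimal $\theta$, and part~(1) and Theorem~\ref{thm:bfk} give the inductive step.
\end{proof}

\section{Torus Actions, I}
\label{sect:act1}

In this section and the next, $S = \Gm$ acts linearly on $V$, commutes with $\Gamma$, and preserves $W$. We write $(Q_i, s_i)$ for the weights of $T \times S$, and $\supp v$ for the set of these weights in which $v$ has a nonzero component. Each model $M^H$ inherits an action of $S$.

For $\nu \in X_*(T)_\Q$, decompose
\[
V = V_{\nu,+} \oplus V_\nu \oplus V_{\nu,-}
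\]
according to the sign of $\langle Q_i,\nu\rangle + s_i$. This is the decomposition attached to a one-parameter subgroup of $T \times S$, namely a positive multiple of $(\nu,1)$. The \emph{fixed models} are
\[
M_\nu = (\Gamma, \chi, V_\nu, W|_{V_\nu}).
\]
Let $\theta$ be generic. The $T$-orbit of a point is $S$-stable exactly when the point lies in some $V_\nu$. The $T$-weights occurring in a semistable point span $X^*(T)_\R$, so they determine $\nu$. Thus the sets $V_\nu(\theta)$ are disjoint, only finitely many are nonempty, and their union is the preimage of $(V(\theta)/T)^S$.

The following condition plays the role of properness.

\begin{defn}
A point $v$ is \emph{balanced} if, for all real numbers $c_i \ge 0$ indexed by $\supp v$, the equation $\sum c_iQ_i = 0$ implies $\sum c_is_i = 0$. A phase $(M,\theta)$ is \emph{complete} if every critical point in $V(\theta)$ is balanced.
\end{defn}

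\subsection{Critical points on attracting spaces}

We will apply the next lemma both to the cocharacter of a crossing and to multiples of $(\nu,1)$.

\begin{lem}\label{lem:weights}
Let $\Gm$ act linearly on $V$, preserving $W$, and write $V = V_+ \oplus V_0 \oplus V_-$. Let $a$ be the sum of the weights of $V_+$, and let $-b$ be the sum of the weights of $V_-$. Suppose that $z \in V_0$ is critical and is the only critical point in $z + V_+$. Then $a \le b$. If $a = b$, then the Hessian of $W$ at $z$ pairs $V_+$ and $V_-$ perfectly, and $z$ is the only critical point in $z + V_-$.
\end{lem}
\begin{proof}
Trivialize the weight subbundles near the image of $z$ in $B$. Choose coordinates $x_i$ on $V_+$ of degree $a_i > 0$, and $y_j$ on $V_-$ of degree $-b_j < 0$. On $z + V_+$, a function of negative degree vanishes, and a function of degree $0$ is constant. So the only partial derivatives of $W$ that can be nonzero there are the
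\[
g_j = \frac{\partial W}{\partial y_j}\Big|_{z + V_+}.
\]
Each $g_j$ is a homogeneous polynomial of degree $b_j$ in the $x_i$. By assumption, the origin is their only common zero.

Fix an integer $t \ge 1$, and restrict to the subspace $L_t$ on which the $x_i$ with $a_i < t$ vanish. The $g_j$ with $b_j < t$ vanish on $L_t$, so the remaining ones cut out the origin in $L_t$. Therefore
\begin{equation}\label{eqn:count}
\#\{ i \mid a_i \ge t\} \le \#\{ j \mid b_j \ge t\}.
\end{equation}
Summing over $t$ gives $a \le b$.

If $a = b$, then~\eqref{eqn:count} is an equality for all $t$. On $L_t$, the $g_j$ with $b_j = t$ are linear forms in the equally numerous variables $x_i$ with $a_i = t$. They are linearly independent, since fewer than $\dim L_t$ equations cannot cut out the origin. As $t$ varies, this says that the Hessian pairing is perfect.

Finally, consider a point of $z + V_-$ other than $z$, and let $t$ be the least $b_j$ for which $y_j \ne 0$. At this point, each $\partial W/\partial x_i$ with $a_i = t$ agrees with its linear part in the $y_j$. By perfectness, one of them is nonzero.
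\end{proof}

\begin{prop}\label{prop:complete}
Consider a crossing of index $k \ge 0$, and suppose that $(M,\theta_+)$ is complete. Then $(M,\theta_-)$ is complete. If $k > 0$, then so is $(M^\lambda,\theta_0)$.
\end{prop}
\begin{proof}
We use Lemma~\ref{lem:weights} for $\lambda$, so that $a - b = k$. Since $W$ is $\lambda$-invariant, a point of $V^\lambda$ is critical for $W$ if and only if it is critical for $W|_{V^\lambda}$.

Call a critical point $z \in V^\lambda(\theta_0)$ \emph{visible} if $z + V_+$ contains a critical point $u \ne z$. In that case $u \in V(\theta_+)$ by~\eqref{eqn:ss}, so $u$ is balanced. Since $\supp z \subset \supp u$, the point $z$ is balanced too. If $k > 0$, the lemma shows that every critical point of $V^\lambda(\theta_0)$ is visible. This proves the second assertion.

Now let $v \in V(\theta_-)$ be critical. We may assume that $v \notin V(\theta_+)$. By~\eqref{eqn:ss}, we then have $v \in z + V_-$ for some $z \in V^\lambda(\theta_0)$, and $v \ne z$. The point $z$ is critical, because it lies in the closure of the $\lambda$-orbit of $v$. If it were not visible, the lemma would give $k = 0$ and then $v = z$. So $z$ is visible, and hence balanced. Pairing with $\lambda$ shows that any nonnegative relation $\sum c_iQ_i = 0$ on $\supp v$ involves only $\supp z$. Thus $v$ is balanced.
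\end{proof}

\subsection{Minimal phases}

We first show that, in a complete phase, critical points have limits under $S$.

\begin{lem}\label{lem:limit}
Let $\theta$ be generic, and let $v \in V(\theta)$ be critical and balanced. There exist $\nu, \nu' \in X_*(T)_\Q$ and critical points $z \in V_\nu(\theta)$ and $z' \in V_{\nu'}(\theta)$ such that $v \in z + V_{\nu,+}$ and $v \in z' + V_{\nu',-}$.
\end{lem}
\begin{proof}
Consider the polyhedron of tuples $c_i \ge 0$, indexed by $\supp v$, with $\sum c_iQ_i = \theta$. It is nonempty. The function $\sum c_is_i$ vanishes on its recession cone, and so attains a minimum. By linear programming duality, there is a $\nu \in X_*(T)_\R$ with $\langle Q_i,\nu\rangle + s_i \ge 0$ on $\supp v$, and with equality wherever a minimizing tuple is nonzero.

The weights for which equality holds span a cone containing $\theta$. They therefore span $X^*(T)_\R$, so $\nu$ is rational. The component $z$ of $v$ in $V_\nu$ is semistable, and it is critical because it lies in the closure of the $(T \times S)$-orbit of $v$. To obtain $\nu'$ and $z'$, maximize instead.
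\end{proof}

\begin{prop}\label{prop:fixed}
Let $(M,\theta)$ be a complete phase with $\theta$ minimal. Then every critical point of $V(\theta)$ lies in some $V_\nu$, and the Hessian of $W$ at that point pairs $V_{\nu,+}$ and $V_{\nu,-}$ perfectly.
\end{prop}
\begin{proof}
Let $\Phi$ be the set of critical points in $\bigsqcup_\nu V_\nu(\theta)$. For $z \in \Phi \cap V_\nu$, put
\[
h(z) = \langle\theta,\nu\rangle, \qquad \eta(z) = \sum_{i=1}^n (\langle Q_i,\nu\rangle + s_i).
\]
The function $h$ takes finitely many values. Up to a positive factor, $\eta(z)$ is the quantity $a - b$ of Lemma~\ref{lem:weights}.

For $z \in \Phi \cap V_\nu$ and $z' \in \Phi \cap V_{\nu'}$, write $z \to z'$ if there is a critical point $v \ne z$ in $(z + V_{\nu,+}) \cap (z' + V_{\nu',-})$. In this situation, $\nu - \nu'$ is nonnegative on $\cone(v)$, and it is positive on one of the generators of that cone. Now $\cone(v)$ is closed and contains the whole chamber of $\theta$. So it contains $\theta$ in its interior, and by minimality it contains $-\kappa$. We conclude that
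\begin{equation}\label{eqn:mono}
z \to z' \quad\Longrightarrow\quad h(z) > h(z') \quad\text{and}\quad \eta(z) \le \eta(z').
\end{equation}

Call $z \in \Phi \cap V_\nu$ \emph{terminal} if it is the only critical point in $z + V_{\nu,+}$. Every point of $z + V_{\nu,+}$ is semistable. So if $z$ is not terminal, Lemma~\ref{lem:limit} provides an arrow $z \to z'$. Since $h$ decreases along arrows, any $z \in \Phi$ begins a chain
\[
z = z_0 \to z_1 \to \cdots \to z_r
\]
with $z_r$ terminal. By~\eqref{eqn:mono} and Lemma~\ref{lem:weights}, we have $\eta(z) \le \eta(z_r) \le 0$. Inverting the action of $S$ preserves the hypotheses and the set $\Phi$, and it changes the sign of $\eta$. Hence $\eta$ vanishes on all of $\Phi$.

The case of equality in Lemma~\ref{lem:weights} now applies at every terminal point. It shows that the Hessian pairing there is perfect. It also shows that no arrow ends at a terminal point $z'$: the point $v$ defining an arrow $z \to z'$ would equal $z'$, and then $\supp z \subset \supp z'$ would force $\nu = \nu'$, contrary to~\eqref{eqn:mono}. So every chain has $r = 0$, and all points of $\Phi$ are terminal.

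Finally, by Lemma~\ref{lem:limit}, any critical $v \in V(\theta)$ lies in $z + V_{\nu,+}$ for some $\nu$ and some $z \in \Phi \cap V_\nu$. Since $z$ is terminal, $v = z$.
\end{proof}

To pass to categories, we need a version of Kn\"orrer periodicity (compare~\cite{kno, hir}) in which the potential is not assumed to be quadratic.

\begin{lem}\label{lem:knorrer}
Let $Z \subset V_\nu$ be a $\Gamma$-stable open set, and let $N \subset V$ be its preimage under the projection to $V_\nu$. Suppose that all critical points of $N$ lie in $Z$, and that the Hessian pairs $V_{\nu,+}$ and $V_{\nu,-}$ perfectly at each point of $Z$. Then $\cD(N,W) \cong \cD(Z, W|_Z)$.
\end{lem}
\begin{proof}
Regard $N = N_+ \oplus N_-$ as a vector bundle on $Z$, with fiber coordinates $(x,y)$. Let $\pi: N \to Z$ and $q: N_+ \to Z$ be the projections, and let $i: N_+ \to N$ be the inclusion. Invariance of $W$ gives $W|_{N_+} = q^*(W|_Z)$, so we have a functor
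\[
i_*q^*: \cD(Z,W|_Z) \to \cD(N,W).
\]
It also gives $W - \pi^*(W|_Z) = \langle g, y\rangle$, where
\[
g(x,y) = \int_0^1 \frac{\partial W}{\partial y}(x,ty)\,dt
\]
is a $\Gamma$-equivariant section of $\pi^*N_-^\vee \otimes \chi$. Let $\cK$ be the Koszul factorization of $\langle g,y\rangle$. Since $y$ is a regular section cutting out $N_+$, we have $i_*q^*\cF \cong \pi^*\cF \otimes \cK$.

As $Z$ is smooth and quasiprojective, we may represent factorizations on it by locally free ones. For two such factorizations $\cF$ and $\cG$, adjunction identifies $\Hom(i_*q^*\cF, i_*q^*\cG)$ with the equivariant hypercohomology of
\[
q^*\cHom(\cF,\cG) \otimes (i^*\cK)^\vee.
\]
Here $(i^*\cK)^\vee$ is the Koszul complex of $g|_{N_+}$. On each fiber, $g|_{N_+}$ is a homogeneous map between positively graded vector spaces, and its linear part is invertible. Solving for the variables in order of increasing degree shows that it is a regular section with zero scheme $Z$. Thus $(i^*\cK)^\vee$ resolves $\cO_Z$, and $i_*q^*$ is fully faithful.

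Its image is a thick subcategory, since its source is idempotent complete. By the Koszul resolution of the zero section of $N_+$, this image contains the direct image of every factorization on $Z$. Proposition~\ref{prop:local}(2) now shows that it is all of $\cD(N,W)$.
\end{proof}

\begin{thm}\label{thm:minimal}
If $(M,\theta)$ is a complete phase and $\theta$ is minimal, then
\[
\cD(M,\theta) \cong \bigoplus_\nu \cD(M_\nu,\theta).
\]
\end{thm}
\begin{proof}
Let $C_\nu$ be the set of critical points in $V_\nu(\theta)$. It is also the critical locus of the phase $(M_\nu,\theta)$. Let $Z_\nu \subset V_\nu(\theta)$ be the open set on which the Hessian pairing is perfect, and let $N_\nu \subset V(\theta)$ be its preimage. By Proposition~\ref{prop:fixed}, the critical locus of $V(\theta)$ is $\bigsqcup C_\nu$, and $C_\nu \subset Z_\nu$.

If a point of $N_\nu$ lies in $V_{\nu'}$, its projection to $V_\nu$ lies in $V_\nu(\theta) \cap V_{\nu'}(\theta)$, so $\nu' = \nu$. The critical locus of $N_\nu$ is therefore $C_\nu$. Proposition~\ref{prop:local}(1) and Lemma~\ref{lem:knorrer} give
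\[
\cD(M,\theta) \cong \bigoplus_\nu \cD(N_\nu,W) \cong \bigoplus_\nu \cD(Z_\nu, W|_{Z_\nu}) \cong \bigoplus_\nu \cD(M_\nu,\theta). \qedhere
\]
\end{proof}

\section{Torus Actions, II}
\label{sect:act2}

We can now treat an arbitrary complete phase. Define
\[
F(M,\theta) = \sum_{\nu \in X_*(T)_\Q} [M_\nu,\theta] \in \fK.
\]
By Proposition~\ref{prop:jh}, this sum is finite, and $\bigoplus_\nu \cD(M_\nu,\theta)$ has type $F(M,\theta)$. A crossing has its own index for each fixed model, and these indices may have both signs. In total, however, they obey the same rule as the index for $M$.

\begin{lem}\label{lem:additive}
At a crossing of index $k$, we have
\[
F(M,\theta_+) - F(M,\theta_-) = k\,F(M^\lambda,\theta_0).
\]
\end{lem}
\begin{proof}
Let $\kappa_\nu$ be the sum of the weights of $V_\nu$, and let $\bar\nu$ be the image of $\nu$ in $X_*(T/\lambda)_\Q$. We have $(M_\nu)^\lambda = (M^\lambda)_{\bar\nu}$. Applying Proposition~\ref{prop:jh}(1) to each fixed model, we obtain
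\[
F(M,\theta_+) - F(M,\theta_-) = \sum_{\mu \in X_*(T/\lambda)_\Q} \Big( \sum_{\bar\nu = \mu} \langle\kappa_\nu,\lambda\rangle \Big)\, [(M^\lambda)_\mu, \theta_0].
\]
The lifts $\nu$ of a given $\mu$ form an affine line parallel to $\lambda$. If $\langle Q_i,\lambda\rangle \ne 0$, exactly one point of this line satisfies $\langle Q_i,\nu\rangle + s_i = 0$. The other weights contribute nothing to $\langle\kappa_\nu,\lambda\rangle$. So each inner sum equals $\sum_i \langle Q_i,\lambda\rangle = k$.
\end{proof}

Here is the main result of the paper.

\begin{thm}\label{thm:main}
Let $(M,\theta)$ be a complete phase. The categories
\[
\cD(M,\theta) \qquad\text{and}\qquad \bigoplus_\nu \cD(M_\nu,\theta)
\]
admit semiorthogonal decompositions whose components are the same, up to order and equivalence. Specifically, both have type $F(M,\theta)$.
\end{thm}
\begin{proof}
It remains to show that $\cD(M,\theta)$ has type $F(M,\theta)$. We use induction on $\dim T$, and then on the number of crossings needed in Lemma~\ref{lem:path}(1). If $\theta$ is minimal, as it always is when $T$ is trivial, the claim follows from Theorem~\ref{thm:minimal}.

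Otherwise, we may assume that $\theta = \theta_+$ for a crossing of index $k \ge 0$ such that $\theta_-$ needs fewer crossings. By Proposition~\ref{prop:complete}, $(M,\theta_-)$ is complete, so $\cD(M,\theta_-)$ has type $F(M,\theta_-)$. If $k > 0$, then $(M^\lambda,\theta_0)$ is also complete, so $\cD(M^\lambda,\theta_0)$ has type $F(M^\lambda,\theta_0)$. Refining the decomposition in Theorem~\ref{thm:bfk}, we see that $\cD(M,\theta_+)$ has type
\[
F(M,\theta_-) + k\,F(M^\lambda,\theta_0).
\]
By Lemma~\ref{lem:additive}, this is $F(M,\theta_+)$.
\end{proof}

\begin{rmk}
Cancellation in Lemma~\ref{lem:additive} already occurs for a plane conic. Let $W = p(x_0x_2 + x_1^2)$, and give $(x_0,x_1,x_2,p)$ the $T$-weights $(1,1,1,-2)$ and the $S$-weights $(1,0,-1,0)$. The crossing from $\theta > 0$ to $\theta < 0$ has index $1$. The fixed models have coordinates $x_0$, $x_2$ and $(x_1,p)$, and their indices are $1$, $1$ and $-1$. So the two fixed points of the conic disappear, while the third fixed model acquires an exceptional object.

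Completeness cannot be omitted from the theorem, as one sees by taking $T$ trivial, $W = 0$, and $V$ a line scaled by $S$.
\end{rmk}

\section{Exceptional Collections and $t$-structures}
\label{sect:exc}

We return to varieties, and we now allow $S$ to be a torus of any rank.

\begin{thm}\label{thm:ci}
Let $X$ be a variety with an $S$-equivariant nef presentation, such as those of Sections~\ref{sect:toric} and~\ref{sect:cox}. There are semiorthogonal decompositions
\[
\Db(X) = \langle \cA_1, \ldots, \cA_m\rangle, \qquad \Db(X^S) = \langle \cA'_1, \ldots, \cA'_m\rangle
\]
and a permutation $\sigma$ such that $\cA_j \cong \cA'_{\sigma(j)}$ for all $j$.
\end{thm}
\begin{proof}
A general one-parameter subgroup of $S$ has the same fixed locus, so we may assume that $S = \Gm$. Let $(M,\theta)$ be the phase attached to the presentation, with $S$ acting on $E^\vee$ by the dual action. By Proposition~\ref{prop:is}, $\cD(M,\theta) \cong \Db(X)$, and every semistable critical point lies in $V'$. The weights of $V'$ lie in an open half-space, so they satisfy no nontrivial nonnegative relation. The phase is therefore complete.

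By equivariance, $f$ restricts to a map $f_\nu: V'_\nu \to E_\nu$, and $M_\nu$ is the model attached to $f_\nu$. At a point of $Y \cap V'_\nu$, the surjection $df$ onto the fiber of $E$ is equivariant for a multiple of $(\nu,1)$, so it is surjective on the parts of weight zero. Thus $f_\nu$ is transverse to the zero section there. The other conditions of Definition~\ref{defn:pres} are inherited from $f$. So $f_\nu$ is a nef presentation of $X_\nu = (Y \cap V'_\nu)/T$, and $\cD(M_\nu,\theta) \cong \Db(X_\nu)$. Since $X^S = \bigsqcup_\nu X_\nu$, the result follows from Theorem~\ref{thm:main}.
\end{proof}

In the two corollaries below, $X$ is as in the theorem and is projective.

\begin{cor}\label{cor:exc}
Suppose that $X^S$ consists of $N$ points. Then $\Db(X)$ has a full exceptional collection of length $N$. It also has a bounded $t$-structure whose heart is a finite-length category with $N$ simple objects.
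\end{cor}
\begin{proof}
The category $\Db(X^S)$ is a direct sum of $N$ copies of $\Db(\Spec\C)$, and each thick subcategory is the sum of some of these copies. So each $\cA_j$ is generated by mutually orthogonal exceptional objects, and there are $N$ of them in all. Glue the standard $t$-structures on the corresponding $N$ admissible copies of $\Db(\Spec\C)$. By~\cite[\S 1.4]{bbd}, the resulting heart has finite length, with one simple object for each copy.
\end{proof}

\begin{cor}
Let $Z$ be a connected component of $X^S$ such that $\Db(Z)$ has no nontrivial semiorthogonal decomposition. Then $\Db(Z)$ is equivalent to an admissible subcategory of $\Db(X)$. If all the components $Z_1, \ldots, Z_N$ have this property, then in a suitable order,
\[
\Db(X) = \langle \Db(Z_1), \ldots, \Db(Z_N)\rangle.
\]
\end{cor}
\begin{proof}
Each $\cA'_j$ is closed under direct summands, so it is the direct sum of its intersections with the categories $\Db(Z_i)$. As $j$ varies, the intersections with $\Db(Z)$ form a semiorthogonal decomposition of $\Db(Z)$. Hence one of them is all of $\Db(Z)$, and the others vanish. Now refine the decomposition of $\Db(X)$ by the corresponding direct sum decompositions of the $\cA_j$. Its components are admissible because $X$ is smooth and projective.
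\end{proof}

By a theorem of Kawatani and Okawa~\cite{ko}, the hypothesis on $Z$ holds whenever its canonical bundle is globally generated. This includes points, curves of positive genus, and Calabi--Yau varieties.

\end{document}
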